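\documentclass[]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,bm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,{\rm d}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\bbm}{{\boldsymbol m}}
\newcommand{\bx}{{\boldsymbol x}}
\newcommand{\bW}{{\boldsymbol W}}
\newcommand{\bY}{{\boldsymbol Y}}
\newcommand{\bsigma}{{\boldsymbol \sigma}}
\newcommand{\ones}{\bm 1}
\newcommand{\ent}{\mathsf s}
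\newcommand{\gauss}{\mathsf g}
\newcommand{\kl}{{\rm kl}}
\DeclareMathOperator{\arctanh}{arctanh}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{Plefka's variational principle at every temperature,\\ external field, and ferromagnetic bias}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Plefka conjectured that the free energy of the Sherrington-Kirkpatrick model is the maximum of the Thouless-Anderson-Palmer (TAP) functional over the magnetizations that satisfy $\beta^2n^{-1}\sum_i(1-m_i^2)^2\le 1$. We prove this conjecture at every temperature and every external field, including the whole region beyond the de Almeida-Thouless line. We show that all near-maximizers solve the TAP equations approximately, and that their coordinates follow the law predicted by the Parisi solution. The results extend to ferromagnetically biased couplings, and hence to $\Z_2$ synchronization with a likelihood of arbitrary temperature. The main step is an explicit linear upper bound on the density of the cavity fields, uniform in the temperature and the field.
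\end{abstract}

\section{Introduction and main results}

Variational inference replaces a sum over exponentially many configurations by an optimization over their mean. To justify it, one must identify both the function to optimize and the set over which to optimize it. For spin glasses, the function has been known since 1977. This paper concerns the set.

Let $\bW\sim{\rm GOE}(n)$, with off-diagonal entries of variance $1/n$. The Sherrington-Kirkpatrick (SK) model at inverse temperature $\beta>0$ and external field $h\in\R$ has limiting free energy
\begin{equation}
\phi(\beta,h)=\lim_{n\to\infty}\frac1n\log\sum_{\bsigma\in\{\pm1\}^n}\exp\Big\{\frac\beta2\langle\bsigma,\bW\bsigma\rangle+h\langle\ones,\bsigma\rangle\Big\}.
\end{equation}
The limit exists almost surely and is given by the Parisi formula \cite{Gue03,Tal06a}. Thouless, Anderson and Palmer \cite{TAP77} proposed to compute it from the following function of $\bbm\in[-1,1]^n$:
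\begin{equation}\label{eq:TAP}
\cG_{\beta,h}(\bbm)=\frac{\beta}{2n}\langle\bbm,\bW\bbm\rangle+\frac hn\langle\ones,\bbm\rangle+\frac1n\sum_{i=1}^n\ent(m_i)+\frac{\beta^2}{4}[1-Q(\bbm)]^2 .
\end{equation}
Here $Q(\bbm)=\|\bbm\|_2^2/n$, and $\ent(m)$ is the entropy of a $\pm1$ variable with mean $m$. Our sign is opposite to that of Fan, Mei and Montanari \cite{FMM21}, so we maximize.

Maximizing \eqref{eq:TAP} over the whole cube gives the wrong answer in general. For instance, when $h=0$ and $\beta>1$, the point $\bbm=\bm0$ already has value $\log2+\beta^2/4>\phi(\beta,0)$. Plefka \cite{Ple82} argued that the expansion leading to \eqref{eq:TAP} converges in the region
\begin{equation}\label{eq:Plefka}
\cP_n=\Big\{\bbm\in[-1,1]^n:\ \frac{\beta^2}{n}\sum_{i=1}^n(1-m_i^2)^2\le1\Big\}.
\end{equation}
The assertion that $\phi(\beta,h)$ is the limit of the maximum of $\cG_{\beta,h}$ over $\cP_n$ is known as Plefka's conjecture. It is stated as an open problem in \cite{CP18,CPS23}.

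The difficulty, pointed out by Chen, Panchenko and Subag \cite{CPS23}, is that \eqref{eq:Plefka} does not make the TAP approximation valid point by point. There are $\bbm\in\cP_n$ at which \eqref{eq:TAP} strictly overestimates the free energy of the configurations around $\bbm$. A proof has to show that the energy of all such points is too low to compete.

\subsection{The variational principle}

\begin{theorem}\label{thm:main}
For every $\beta>0$ and $h\in\R$, almost surely,
\[
\lim_{n\to\infty}\ \max_{\bbm\in\cP_n}\cG_{\beta,h}(\bbm)=\phi(\beta,h).
\]
The same holds for the supremum over the set where the inequality in \eqref{eq:Plefka} is strict.
\end{theorem}

Our second result describes the optimizers. Let $q_\star$ be the largest point in the support of the Parisi measure. Let $\nu_\star$ be the law of the magnetization of a spin in a pure state, as predicted by the Parisi solution. It is defined in Section~\ref{sec:parisi}, and has second moment $q_\star$.

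\begin{theorem}\label{thm:states}
Fix $\beta>0$ and $h\in\R$. Almost surely, every sequence $\bbm^n\in\cP_n$ with $\cG_{\beta,h}(\bbm^n)\to\phi(\beta,h)$ has the following properties. The empirical law of its coordinates converges weakly to $\nu_\star$, so that $Q(\bbm^n)\to q_\star$, and
\begin{equation}\label{eq:TAPeq}
\frac1n\Big\|\bbm^n-\tanh\big(\beta\bW\bbm^n+h\ones-\beta^2[1-Q(\bbm^n)]\bbm^n\big)\Big\|_2^2\to0 .
\end{equation}
\end{theorem}

The proof of Theorem~\ref{thm:main} is in Section~\ref{sec:main}. The lower bound, and the upper bound for $Q(\bbm)\ge q_\star$, follow quickly from the work of Chen and Panchenko \cite{CP18}. The new part is the upper bound for $Q(\bbm)<q_\star$. We compare such a point with the equilibrium state at a smaller inverse temperature $b$. With $d=\beta^2-b^2$, the last term of \eqref{eq:TAP} then produces an excess of $d^2/(4\beta^2)$. Condition \eqref{eq:Plefka} forces the loss of magnetization to be shared among many spins. We show that few spins have a small cavity field, so that this sharing costs more than the excess. The argument applies when the state at $b$ is marginally stable. A separate monotonicity argument reduces the other cases to this one.

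\begin{remark}
We use as an input Lopatto's recent theorem that the support of the Parisi measure is an interval \cite{Lop26b,Lop26c}. It is stated as (P3) in Section~\ref{sec:parisi}, and we do not reprove it.
\end{remark}

\begin{remark}
In \cite{FMM21}, the Kac-Rice formula is used to exclude TAP critical points beyond a level identified with the one-step replica symmetry breaking free energy. For critical points in $\cP_n$, Theorem~\ref{thm:main} replaces this level by $\phi(\beta,h)$. Theorem~\ref{thm:states} shows that approximate critical points reach it. We do not prove that exact critical points do.
\end{remark}

\subsection{Ferromagnetic bias and $\Z_2$ synchronization}

In $\Z_2$ synchronization one observes $\bY=(\lambda/n)\bx\bx^{\mathsf T}+\bW$, where $\bx\in\{\pm1\}^n$ and $\lambda>0$. Consider the Gibbs measure proportional to $\exp\{\beta\langle\bsigma,\bY\bsigma\rangle/2\}$, with partition function $Z_n(\beta,\lambda)$. It is the Bayes posterior when $\beta=\lambda$, and a misspecified posterior otherwise. Let $\cG^{\bY}_\beta$ be the function \eqref{eq:TAP} with $h=0$ and with $\bY$ in place of $\bW$.

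\begin{theorem}\label{thm:sync}
For every $\beta,\lambda>0$, almost surely,
\begin{equation}\label{eq:sync}
\lim_{n\to\infty}\max_{\bbm\in\cP_n}\cG^{\bY}_\beta(\bbm)=\lim_{n\to\infty}\frac1n\log Z_n(\beta,\lambda)=\max_{|t|\le1}\Big\{\phi(\beta,\beta\lambda t)-\frac{\beta\lambda t^2}{2}\Big\}.
\end{equation}
Let $\mathcal T$ be the set of maximizers on the right. If $\bbm^n\in\cP_n$ attains the limit, then the distance from $\langle\bx,\bbm^n\rangle/n$ to $\mathcal T$ tends to zero, and \eqref{eq:TAPeq} holds with $(\bY,0)$ in place of $(\bW,h)$. Under the Gibbs measure, $\langle\bx,\bsigma\rangle/n$ also concentrates near $\mathcal T$.
\end{theorem}

The formula for $\log Z_n(\beta,\lambda)$ is due to Chen \cite{Che14}. What is new is that the constrained TAP problem reproduces it in every phase.

\subsection{Notations}

We write $g$ for a standard normal variable and $\gauss$ for its density. We write $\kl(m\|m')$ for the relative entropy between $\pm1$ variables with means $m$ and $m'$. When $m$ denotes a magnetization, $a$ denotes $1-m^2$. By symmetry we assume $h\ge0$. Decimal constants in inequalities are rounded in the safe direction.

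\section{Related literature}

Chen and Panchenko \cite{CP18} proved that $\phi(\beta,h)$ is the maximum of \eqref{eq:TAP} under the constraint $Q(\bbm)\ge q_\star$, which refers to the Parisi measure. They asked whether it can be replaced by \eqref{eq:Plefka}. Chen, Panchenko and Subag \cite{CPS23} computed the exact correction term at every $\bbm$. They found a one-parameter family of conditions under which it equals the classical one, and showed that \eqref{eq:Plefka} is necessary for this. These are the closest earlier results. For spherical spins, where Plefka's condition depends only on $Q(\bbm)$, the variational principle was proved by Belius and Kistler \cite{BK19}. See also \cite{BFK23,BBF26}. Concavity of \eqref{eq:TAP} is studied in \cite{GSS22}, and the TAP equations in \cite{Bol14,AJ19}.

For $\Z_2$ synchronization with $\beta=\lambda$ large, Fan, Mei and Montanari \cite{FMM21} showed that the TAP optimizer recovers the posterior mean. Celentano, Fan and Mei \cite{CFM23} constructed a local optimizer with this property for all $\beta=\lambda>1$.

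Lopatto proved replica symmetry up to the de Almeida-Thouless line \cite{Lop26a} and determined the structure of the Parisi measure beyond it \cite{Lop26b,Lop26c}. Several of the shape properties in Lemmas~\ref{lem:backward} and~\ref{lem:forward} have counterparts in \cite{Lop26b}, and Proposition~\ref{prop:density}(b) adapts his zero-field bound on the top atom. The idea that small fields are linearly rare at low temperature goes back to \cite{TAP77} and was developed in \cite{SD84}. The Gaussian comparison in Appendix~\ref{app:guerra} is Guerra's \cite{Gue03}, in a form used for TAP functionals in \cite{CP18,Bou26}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{The Parisi solution}\label{sec:parisi}

We measure overlaps $q$ in the units $t=\beta^2q$. For a distribution function $\zeta$ on $[0,\beta^2]$, let $\Phi$ solve
\begin{equation}\label{eq:PDE}
\Phi_t+\tfrac12\big(\Phi_{xx}+\zeta(t)\Phi_x^2\big)=0,\qquad \Phi(\beta^2,x)=\log2\cosh x .
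\end{equation}
Set $M=\Phi_x$ and $\chi=\Phi_{xx}>0$, and define the diffusion
\begin{equation}\label{eq:SDE}
{\rm d}X_t=\zeta(t)M(t,X_t)\de t+{\rm d}B_t,\qquad X_0=h .
\end{equation}
Inside expectations, functions are evaluated at $(t,X_t)$. The spatial derivatives of $\Phi$ are bounded and continuous. They depend continuously on $\zeta\in L^1$, as do $\Phi$ and $X$ \cite{AC15a}. By It\^o's formula,
\begin{equation}\label{eq:Ito}
\frac{\rm d}{{\rm d}t}\E M^2=\E\chi^2,\qquad \frac{\rm d}{{\rm d}t}\E\chi=-\zeta\,\E\chi^2,\qquad \frac{\rm d}{{\rm d}t}\E\chi^2=\E[\chi_x^2-2\zeta\chi^3].
\end{equation}
We use the following known results.
\begin{itemize}
\item[(P1)] We have $\phi(\beta,h)=\min_\zeta\{\Phi(0,h)-(2\beta^2)^{-1}\int t\zeta(t)\de t\}$ \cite{Tal06a}. The minimizer $\zeta_\beta$ is unique \cite{AC15b}, hence weakly continuous in $\beta$. The function $\phi$ is convex in $\beta$, and $\partial_\beta\phi=\beta^{-3}\int t\zeta_\beta(t)\de t$ \cite{Tal06b}.
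\item[(P2)] For $\zeta=\zeta_\beta$ and $t$ in the support of ${\rm d}\zeta_\beta$, we have $\E M^2=t/\beta^2$ and $\E\chi^2\le1/\beta^2$ \cite{AC15a,JT17}.
\item[(P3)] The support of ${\rm d}\zeta_\beta$ is an interval $[\tau_\beta,\theta_\beta]$, possibly a single point \cite{Lop26a,Lop26b,Lop26c}. Thus $q_\star=\theta_\beta/\beta^2$.
\item[(P4)] We have $\lim_{\eta\downarrow0}\lim_{n}\E\max_{|Q(\bbm)-q_\star|\le\eta}\cG_{\beta,h}(\bbm)=\phi(\beta,h)$ \cite[Theorem 1]{CP18}.
\end{itemize}
For $\zeta=\zeta_\beta$ and $t\ge\theta_\beta$ we have $M=\tanh x$ and $\chi=\sech^2x$. We let $\nu_\star$ be the law of $\tanh X_{\theta_\beta}$. The field $h$ is fixed throughout. We call $\beta$ \emph{marginal} if $\beta^2\E\sech^4X_{\theta_\beta}=1$. By (P2), (P3) and \eqref{eq:Ito}, $\beta$ is marginal whenever $\tau_\beta<\theta_\beta$.

\subsection{Variational upper bound}

Call $(\nu,e)$ a \emph{limit point} if, along some subsequence, there are $\bbm^n\in[-1,1]^n$ whose empirical laws converge to $\nu$ and for which $\cG_{\beta,h}(\bbm^n)\to e$. Write $\theta(\nu)=\beta^2\int m^2\de\nu$.

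Fix $\theta\in[0,\beta^2]$, $z\in(0,1]$, a nondecreasing $\zeta:[0,\theta)\to[0,z]$, and a continuous $U:[-1,1]\to\R$. Let $\Psi$ solve \eqref{eq:PDE} on $[0,\theta]$ with $\Psi(\theta,x)=\log2\cosh x$, and let $X$ solve \eqref{eq:SDE} with $M=\Psi_x$. With $v=\beta^2-\theta$, define
\begin{align}
f_U(x)&=\max_{|m|\le1}\big\{U(m)-\kl(m\|\tanh x)\big\},\nonumber\\
\cB(\theta,\zeta,z,U)&=\Psi(0,h)-\frac1{2\beta^2}\int_0^\theta t\zeta(t)\de t+\frac{v^2}{4\beta^2}+\frac1z\log\E e^{zf_U(X_\theta)}.\label{eq:B}
\end{align}
When $U=0$, this is the functional in (P1), evaluated at $\zeta$ extended by $1$ on $[\theta,\beta^2]$. The following is proved in Appendix~\ref{app:guerra}.

\begin{proposition}\label{prop:guerra}
Almost surely, the following hold for all $h$. Every limit point $(\nu,e)$ satisfies
\[
e+\int U\de\nu\le\cB(\theta(\nu),\zeta,z,U)\qquad\text{for all }\zeta,z,U .
\]
Moreover, $\max_{Q(\bbm)=q_\star}\cG_{\beta,h}(\bbm)\to\phi(\beta,h)$.
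\end{proposition}

For $A,K\ge0$, set
\begin{equation}\label{eq:C}
U_{A,K}(m)=\frac A2a-\frac K4a^2,\qquad \cC(\theta,\zeta,z,A,K)=\cB(\theta,\zeta,z,U_{A,K})-\frac{2Av-K}{4\beta^2}.
\end{equation}
If $\beta^2\int a^2\de\nu\le1$, then Proposition~\ref{prop:guerra} gives $e\le\cC(\theta(\nu),\zeta,z,A,K)$. Call $\theta\in(0,\beta^2)$ \emph{admissible} if $\beta^2-\theta<\beta$.

\subsection{Density of cavity fields and choice of multipliers}

The next estimate is the core of the proof. It is proved in Section~\ref{sec:density}.

\begin{proposition}\label{prop:density}
Let $b$ be marginal, with $\theta_b>0$. Let $u=b^2-\theta_b$, and let $P$ be $b^2$ times the density of $|X_{\theta_b}|$ for $\zeta=\zeta_b$. Then $\int_0^\infty P\sech^2=u$, $\int_0^\infty P\sech^4=1$, and the following hold.
\begin{itemize}
\item[(a)] $P'(x)-\zeta_b(\theta_b-)\tanh(x)P(x)\le0.27\,x/u$ for $x\ge0$.
\item[(b)] $\zeta_b(\theta_b-)\le0.63$ and $1\le u\le1.8$.
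\item[(c)] $P(x)\le0.9\,(x+u)$ whenever $\tanh x\ge1/\sqrt2$.
\end{itemize}
\end{proposition}

In Section~\ref{sec:marginal} we deduce the following.

\begin{proposition}\label{prop:marginal}
Let $b<\beta$ be marginal, with $\theta_b$ admissible. Then there are $A,K\ge0$ such that
\[
\cC(\theta_b,\zeta_b,0.63,A,K)\le\phi(\beta,h)-\frac{(\beta^2-b^2)^2}{2000\,\beta^2}.
\]
\end{proposition}

When no marginal $b$ is available, we take $\zeta=0$ and use the next result, proved in Section~\ref{sec:gaussian}.

\begin{proposition}\label{prop:gaussian}
The function $\cR(\theta)=\inf_{A,K\ge0}\lim_{z\downarrow0}\cC(\theta,0,z,A,K)$ is strictly increasing on the admissible interval.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:conclude}

Work on the event of Proposition~\ref{prop:guerra}, and assume that $\|\bW\|_{\rm op}\le3$ for large $n$. Then $\cG_{\beta,h}$ is uniformly continuous in the norm $\|\cdot\|_2/\sqrt n$, uniformly in $n$. Let $T_\delta(m)=(1-\delta)m+\delta\sign(m)$, with $\sign(0)=1$. This map strictly decreases $a$ wherever $a>0$.

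We first note that $b\mapsto\theta_b$ is continuous. Indeed, ${\rm d}\zeta_b$ is weakly continuous in $b$, and by Proposition~\ref{prop:density}(b) it has an atom of mass at least $0.37$ at the top of its support. It follows that the set of marginal $b$ is closed.

\medskip\noindent{\bf Step 1. Upper bound.}
Let $(\nu,e)$ be a limit point with $\beta^2\int a^2\de\nu\le1$. If $\theta(\nu)\ge\theta_\beta$, then $e\le\cB(\theta(\nu),\zeta_\beta,1,0)=\phi(\beta,h)$. We claim that
\begin{equation}\label{eq:strict}
\theta(\nu)<\theta_\beta\quad\Longrightarrow\quad e<\phi(\beta,h).
\end{equation}
For admissible $\theta<\theta_\beta$, let $b(\theta)$ be the largest $b<\beta$ with $\theta_b=\theta$. It exists because $\theta_b\le b^2$, and it increases with $\theta$.

Suppose $b(\theta)$ is not marginal. Let $b'$ be the smallest marginal value in $(b(\theta),\beta]$, or $b'=\beta$ if there is none. Then $\theta_{b'}>\theta$, and ${\rm d}\zeta_{b'}$ is a point mass by continuity. We have $\cR(\theta_{b'})\le\phi(\beta,h)$. This follows by taking $A=K=0$ if $b'=\beta$, and from Proposition~\ref{prop:marginal} and Jensen's inequality otherwise. Proposition~\ref{prop:gaussian} then gives $\cR(\theta)<\phi(\beta,h)$.

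Now apply $T_\delta$ to the vectors that define $(\nu,e)$. For small $\delta>0$ this gives limit points $(\nu_\delta,e_\delta)$ with $\beta^2\int a^2\de\nu_\delta<1$. Then $\theta(\nu_\delta)$ is admissible by Cauchy-Schwarz. Also $\theta(\nu_\delta)\downarrow\theta(\nu)$ and $e_\delta\to e$ as $\delta\downarrow0$. If some $b(\theta(\nu_\delta))$ is not marginal, then $e_{\delta'}\le\cR(\theta(\nu_\delta))<\phi(\beta,h)$ for all $\delta'\le\delta$. If they are all marginal, Proposition~\ref{prop:marginal} bounds $e_\delta$ away from $\phi(\beta,h)$, uniformly in small $\delta$. This proves \eqref{eq:strict}.

\medskip\noindent{\bf Step 2. Lower bound.}
Let $(\nu,e)$ be a limit point with $e=\phi(\beta,h)$ and $\theta=\theta(\nu)\ge\theta_\beta$. Proposition~\ref{prop:guerra} with $\zeta=\zeta_\beta$ gives $\eta\int U\de\nu\le\log\E\exp f_{\eta U}(X_\theta)$. By Pinsker's inequality, $f_{\eta U}(x)/\eta\to U(\tanh x)$ uniformly as $\eta\downarrow0$. Applying this to $\pm U$, we get
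\begin{equation}\label{eq:law}
\nu\ \text{is the law of}\ \tanh X_\theta .
\end{equation}
Hence the maximizers of $\cG_{\beta,h}$ on $\{Q=q_\star\}$ have empirical laws converging to $\nu_\star$. By (P2), $\beta^2\int a^2\de\nu_\star\le1$. Their images under $T_\delta$ therefore satisfy \eqref{eq:Plefka} strictly for large $n$. Letting $\delta\downarrow0$ completes the proof. \qed

\section{Proof of Proposition \ref{prop:density}}\label{sec:density}

In this section the inverse temperature is $b$. We drop the subscript $b$, and set $\eps=b^{-2}$ and $I(t)=\int_t^{b^2}\zeta$. Thus $I(\theta)=u$. Marginality, (P2), (P3) and \eqref{eq:Ito} give
\begin{equation}\label{eq:moments}
\E M^2=\eps t,\qquad\E\chi^2=\eps,\qquad\E\chi=\eps I(t)\qquad\text{for }t\in[\tau,\theta].
\end{equation}
On $(\tau,\theta)$ they also give $\zeta=\E\chi_x^2/(2\E\chi^3)$, so $\zeta$ is positive and continuous there. If $h>0$, then $M(0,h)>0$, and so $\tau>0$.

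Let $p(t,\cdot)$ and $\gamma_t$ be the densities of $|X_t|$ and $|h+B_t|$ on $[0,\infty)$. They agree for $t\le\tau$. Note that $\gamma_t(x)\propto\cosh(hx/t)e^{-x^2/2t}$, which is nonincreasing when $h^2\le t$. The following two lemmas are proved in Appendix~\ref{app:shape}.

\begin{lemma}\label{lem:backward}
Let $r=\chi/(1-M^2)=\partial_x\arctanh M$. Then $\zeta(t)\le r\le1$. On $x\ge0$, the function $\chi(t,\cdot)$ is nonincreasing and $r(t,\cdot)$ is nondecreasing.
\end{lemma}

\begin{lemma}\label{lem:forward}
For $t>0$, the following hold on $x\ge0$.
\begin{itemize}
\item[(a)] The function $p\,e^{-\zeta(t-)\Phi}/\gamma_t$ is nonincreasing.
\item[(b)] If $\tau>0$ and $\gamma_\tau'(x)\le Cx$ with $C\ge0$, then $p_x-\zeta(t-)Mp\le Cx$ for $t\ge\tau$.
\item[(c)] The function $p\,e^{x^2/2t}$ is nondecreasing.
\end{itemize}
\end{lemma}

At fixed $t$ we often use $\mu=M(t,x)\in[0,1)$ as the space variable, so that ${\rm d}\mu=\chi\de x$. Then \eqref{eq:moments} gives
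\begin{equation}\label{eq:mu}
\int_0^1p\de\mu=\eps I,\qquad\int_0^1p\chi\de\mu=\eps,\qquad r(t,0)=\chi(t,0)\ge\max(\sqrt\eps,\,1/I).
\end{equation}

\subsection{The effect of the field}

A strong field makes $\gamma_\tau$ increase near the origin. Marginality limits this effect.

\begin{lemma}\label{lem:field}
Suppose $h^2>\tau$. Then $I(\tau)\le0.605\sqrt\tau$, and for $x\ge0$,
\[
\gamma_\tau'(x)\le0.31\,\eps,\qquad\gamma_\tau'(x)\le0.27\,\eps x/I(\tau).
\]
\end{lemma}

\begin{proof}
For $c\ge1$ and $y\ge0$ we have $\gauss(y-c)+\gauss(y+c)\le2\gauss(1)$. Indeed, for $y\le1$ the left side decreases in $c$, and at $c=1$ it decreases in $y$. For $y\ge1$ it is at most $\gauss(0)+\gauss(2)$. Hence $\gamma_\tau\le\bar p:=2\gauss(1)/\sqrt\tau$.

Let $s=\eps\tau$, so that $s=\E M^2=\tau\E\chi^2$ at time $\tau$. We show that $s>4/5$. First,
\[
s(1-s)\le\tau\bar p^{\,2}\int_0^1\chi\de\mu\int_0^1\frac{1-\mu^2}{\chi}\de\mu .
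\]
For $\mu<\mu'$, write $a=1-\mu^2$ and $a'=1-\mu'^2$. By Lemma~\ref{lem:backward}, the ratio $\varrho=\chi(\mu')/\chi(\mu)$ lies in $[a'/a,1]$, and so $a\varrho+a'/\varrho\le a+a'$. By symmetrization, the product of the two integrals is at most $\int_0^1a\de\mu=2/3$. Therefore $s(1-s)\le4/(3\pi e)<0.16$, and $s\notin[1/5,4/5]$.

Next, $|M(\tau,x)|\ge\tanh(\sqrt\eps|x|)$ by Lemma~\ref{lem:backward} and \eqref{eq:mu}. With $Y=\sqrt s(1+g)$, the assumption $h^2>\tau$ gives
\[
s\ge\E\tanh^2Y\ge\E\frac{Y^2}{1+Y^2}\ge\frac{(\E Y^2)^2}{\E Y^2+\E Y^4}=\frac{2s}{1+5s}.
\]
So $s\ge1/5$, and hence $s>4/5$. The three claims now follow from $\eps I(\tau)\le\bar p$, from $\gamma_\tau'\le\gauss(1)/\tau$, and from $\gamma_\tau''\le4\gauss(\sqrt3)\tau^{-3/2}$ with $\gamma_\tau'(0)=0$.
\end{proof}

\subsection{A bound along one curve}

Let $\mu_0=1/\sqrt2$ and $y_0=\arctanh\mu_0=0.88137\ldots$ Define $x_0(t)$ by $M(t,x_0(t))=\mu_0$. By Lemma~\ref{lem:backward} and \eqref{eq:mu},
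\begin{equation}\label{eq:x0}
y_0\le x_0\le y_0I,\qquad\text{and}\qquad x_0\,\chi(t,x)\ge y_0(1-M^2)\quad\text{for }x\ge x_0 .
\end{equation}

\begin{lemma}\label{lem:curve}
For $t\in[\tau,\theta]$ with $t>0$, we have $p(t,x_0)\le0.9\,\eps(x_0+I)$.
\end{lemma}

\begin{proof}
Write $p_0=p(t,x_0)$ and $\eta=x_0^2/(2t)$. Since $x_0=\int_0^{\mu_0}\chi^{-1}\de\mu$, Cauchy-Schwarz together with \eqref{eq:mu} and \eqref{eq:x0} gives
\begin{equation}\label{eq:CS}
\eps(x_0+I)\ge\Lambda(p)+\int_{\mu_0}^1\big[1+y_0(1-\mu^2)\big]p\de\mu,\qquad\Lambda(p):=\int_0^{\mu_0}p\de\mu+\Big(\int_0^{\mu_0}\sqrt p\de\mu\Big)^2.
\end{equation}

For $\mu\ge\mu_0$, convexity of $y=\arctanh M$ in $x$ gives $x/x_0\le y/y_0$. So $p\ge p_0\exp\{-\eta(y^2/y_0^2-1)\}$ by Lemma~\ref{lem:forward}(c). The weight $1+y_0(1-\mu^2)$ has mass $0.3611\ldots$ on $[\mu_0,1]$. Using $\sech^2y\le4e^{-2y}$, its integral against $y^2/y_0^2-1$ is at most
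\[
(2y_0+1)e^{-2y_0}/y_0^2+(2y_0+\tfrac12)e^{-4y_0}/y_0\le0.6859 .
\]
By Jensen's inequality, the second term in \eqref{eq:CS} is at least $0.361\,p_0e^{-1.9\eta}$.

For $\mu\le\mu_0$, the bound $\zeta\le r$ gives
\begin{equation}\label{eq:w}
e^{-\zeta(t-)[\Phi(t,x_0)-\Phi(t,x)]}\ge w(\mu):=[2(1-\mu^2)]^{-1/2}.
\end{equation}
We have $\int_0^{\mu_0}w=\pi/(4\sqrt2)$. From $(1-\mu^2)^{-1/4}\ge1+\mu^2/4+5\mu^4/32$ we get $\int_0^{\mu_0}\sqrt w\ge0.74209\cdot2^{-1/4}$. Hence $\Lambda(w)\ge0.9447$.

\medskip\noindent{\bf Case 1: $h^2\le\tau$.}
Let $\vartheta(\eta)=\eta-\log\cosh\sqrt{2\eta}$, a convex function vanishing at $0$. For $x\le x_0$, the ratio $\gamma_t(x)/\gamma_t(x_0)$ decreases in $h$, so
\[
\log\frac{\gamma_t(x)}{\gamma_t(x_0)}\ge\vartheta(\eta)-\vartheta(\eta x^2/x_0^2)\ge(1-2\mu^2)\,\vartheta(\eta).
\]
The last step uses $x/x_0\le\mu/\mu_0$, which holds because $M$ is concave on $x\ge0$. By Lemma~\ref{lem:forward}(a), $p\ge p_0we^{(1-2\mu^2)\vartheta}$. Linearizing in $\vartheta$ gives $\Lambda(p)\ge p_0(0.9447+0.6\vartheta)$, because
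\[
\int_0^{\mu_0}(1-2\mu^2)w+\int_0^{\mu_0}\sqrt w\int_0^{\mu_0}(1-2\mu^2)\sqrt w\ \ge\ \frac1{2\sqrt2}+\frac{0.742}{3}\ \ge\ 0.6 .
\]
The tangent at $\eta=0.72$ gives $\vartheta\ge0.305\eta-0.0935$. Also $\min_\eta\{0.183\eta+0.361e^{-1.9\eta}\}\ge0.2235$. Thus the right side of \eqref{eq:CS} is at least $1.112\,p_0$, which exceeds $p_0/0.9$.

\medskip\noindent{\bf Case 2: $h^2>\tau$.}
Since $I$ is nonincreasing, Lemma~\ref{lem:field} and \eqref{eq:x0} give $\eta\le0.1422$. Integrating Lemma~\ref{lem:forward}(b) with $C=0.27\eps/I(\tau)$, and using \eqref{eq:w}, we get for $x\le x_0$
\[
p\ge wp_0-Cx_0^2/2\ge w\,(p_0-Cx_0^2/\sqrt2).
\]
By \eqref{eq:x0}, $x_0^2/I\le y_0^2(x_0+I)/(1+y_0)$, so $Cx_0^2/\sqrt2\le0.079\,\eps(x_0+I)$. Now \eqref{eq:CS} gives $1.075\,\eps(x_0+I)\ge(0.9447+0.275)\,p_0$, which suffices.
\end{proof}

\subsection{Proof of Proposition \ref{prop:density}}

The two integral identities are \eqref{eq:moments} at $t=\theta$. They imply $u\ge1$. Part (a) follows from Lemma~\ref{lem:forward}(a) if $h^2\le\tau$, and from Lemmas~\ref{lem:forward}(b) and~\ref{lem:field} otherwise.

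For (b), let $z=\zeta(\theta-)$ and $p_3=\int P\sech^6$. Integrate (a) against $\tanh\cdot\sech^4$ and against $\tanh\cdot\sech^2$. This gives
\begin{equation}\label{eq:parts}
(4-z)-(5-z)p_3\le0.045,\qquad(2-z)(u-1)\le1+0.135/u .
\end{equation}
If $\tau=\theta$, then $z=0$. Otherwise $z=\E\chi_x^2/(2\E\chi^3)=2(1-p_3)/p_3$, and the first inequality becomes $z^2-3.955z+2.09\ge0$. As $z\le1$, this forces $z\le0.63$. The second inequality then gives $u\le1.8$.

For (c), let $\bar p(t,x)=0.9\eps(x+I(t))$ and $\cL^*f=f_t-\frac12f_{xx}+\zeta(Mf)_x$. Then $\cL^*p=0$. For $x\ge x_0(t)$, since $I'=-\zeta$ and $y_0(1+\mu_0)>1$, we get from \eqref{eq:x0}
\[
\cL^*\bar p=0.9\,\eps\zeta\,\big[\chi(x+I)-(1-M)\big]\ge0 .
\]
Consider the region $\{\tau\le t<\theta,\ x\ge x_0(t)\}$. On its lateral boundary, $p\le\bar p$ by Lemma~\ref{lem:curve}. If $\tau>0$, the inequality extends along $t=\tau$, because $\gamma_\tau'\le0.9\eps$ in both cases above. This already proves (c) when $\tau=\theta$. If $\tau=0$, then $h=0$ and $p\to0$ uniformly on $x\ge y_0$ as $t\downarrow0$. Also $p\to0$ as $x\to\infty$. The zeroth-order coefficient $\zeta\chi$ of $\cL^*$ is positive, so the maximum principle gives $p\le\bar p$ in the region. Letting $t\uparrow\theta$ proves (c). \qed

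\section{Proof of Proposition \ref{prop:marginal}}\label{sec:marginal}

Let $P$ and $u$ be as in Proposition~\ref{prop:density}. Set $d=\beta^2-b^2$ and $z=0.63$. Then $v=u+d<\beta$, so
\begin{equation}\label{eq:b2}
b^2\ge(u+d)^2-d,\qquad d/\beta^2\le(v-1)/v^2\le1/4 .
\end{equation}
We choose
\[
A=d,\qquad K=kd,\qquad k=\begin{cases}2&\text{if }d\le4,\\1+d/2&\text{if }d>4.\end{cases}
\]
Let $\omega(m)=a/2-ka^2/4$, so that $U_{A,K}=d\omega$. Write $a_0=\sech^2x$ and $\omega_0=\omega(\tanh x)$, and set
\[
f=f_{d\omega},\qquad F=(e^{zf}-1)/z,\qquad S=\int_0^\infty PF\de x .
\]
We have $\int P\omega_0=u/2-k/4$ and $d\omega_0\le f\le\bar f:=d/(4k)\le1/2$. Hence $F\le f+0.351f^2$.

\subsection{The cost of changing the magnetizations}

\begin{lemma}\label{lem:cost}
We have $S\le d(u/2-k/4)+Bd^2$, where
\[
B=\begin{cases}(1+0.044d)\Big(\dfrac1{10.6+8d}+0.0684+0.0351u+0.0085d\Big)+0.022(u-1)&\text{if }d\le4,\\[2mm]
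0.1838+[0.1527-0.083(1.8-u)]/k&\text{if }d>4.\end{cases}
\]
\end{lemma}

\begin{proof}
Let $m_*=\sqrt{1-1/k}$ be the positive maximizer of $\omega$, and let $x_*=\arctanh m_*\ge y_0$. Proposition~\ref{prop:density}(c) applies on $x\ge x_*$.

For $x\ge x_*$ and $s\ge0$, the maximizer defining $f_{s\omega}(x)$ is the unique $m\ge m_*$ with $x=\xi_s(m):=\arctanh m+s|\omega'(m)|$. Therefore $\partial_sf_{s\omega}=\omega(m)$ and $\partial_s^2f_{s\omega}=\omega'(m)^2/\xi_s'(m)$. Taylor's formula in $s$ and the substitution $x=\xi_s(m)$ give
\begin{equation}\label{eq:outer}
O:=\frac1{d^2}\int_{x_*}^\infty(f-d\omega_0)(x+u)\de x=\frac12\int_{m_*}^1\omega'^2\,(\arctanh m+u)\de m+\frac d6\int_{m_*}^1|\omega'|^3\de m ,
\end{equation}
where $|\omega'|=m(1-ka)$.

\medskip\noindent{\bf Case 1: $d\le4$.}
Here $|\omega'|=m(2m^2-1)$, and direct integration over $[m_*,1]$ gives
\[
\int\omega'^2\le0.07783,\qquad\int\omega'^2\arctanh m\le0.15186,\qquad\int|\omega'|^3=\frac9{160}.
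\]
Hence $0.9\,O\le0.0684+0.0351u+0.0085d$.

For $x\le x_*$, put $m_0=\tanh x$. The maximizer lies in $[m_0,m_*]$, where
\[
\kl(m\|m_0)\ge\frac{(m-m_0)^2}{2a_0}\ge c\,(a-a_0)^2,\qquad c=\frac1{2a_0(m_*+m_0)^2}.
\]
Since $\omega=1/8-(a-1/2)^2/2$, maximizing over $a$ gives $f-d\omega_0\le d^2(a_0-1/2)^2/(4c+2d)$. With $\varrho=\sqrt2m_0\in[0,1]$,
\[
\frac{(a_0-1/2)^2}{4ca_0^2}=\frac{(1-\varrho^2)^2(1+\varrho)^2}{16(1-\varrho^2/2)}\le\frac{(1-\varrho)^{3/2}(1+\varrho)^{7/2}}{16}\le\frac1{10.6},
\]
the maximum being at $\varrho=2/5$. Also $(a_0-1/2)^2\le a_0^2/4$. So $f-d\omega_0\le d^2a_0^2/(10.6+8d)$. Using $\int Pa_0^2=1$, we obtain
\[
\int Pf\le\frac{d(u-1)}2+d^2\Big(\frac1{10.6+8d}+0.9\,O\Big).
\]
Since $0\le f\le d/8$, we have $F\le(1+0.044d)f$, and the claim follows.

\medskip\noindent{\bf Case 2: $d>4$.}
Let $y=1/k<1/3$, so that $\bar f=(1-y)/2$. For $x\le x_*$,
\[
F-d\omega_0\le0.351\bar f^2+\frac K4(a_0-y)^2\le d^2a_0^2\Big(\frac{\bar f}4+0.022y^2\Big).
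\]
For the second inequality, divide by $a_0^2$. The middle term becomes convex in $1/a_0$, so it is enough to check $a_0=1$ and $a_0=y$.

For $x\ge x_*$ we have $0\le f\le\bar f$, so
\[
F-d\omega_0\le(1+0.351\bar f)(f-d\omega_0)+0.351\bar fd\,\omega_0 .
\]
Since $\omega_0\le a_0/2$ and $m_*^2\ge2/3$, we have $\int_{x_*}^\infty\omega_0(x+u)\de x\le0.32$. In \eqref{eq:outer}, change variables to $ka\in[0,1]$, and use $m\le1$ and $\arctanh m\le\frac12\log(4/a)$. This gives
\[
O\le\frac y{12}\Big(u+\frac{11}{12}+\frac12\log\frac4y\Big)+\frac{\bar f}{12}\le\frac1{18}+\frac{y(u+1.16)}{12},
\]
where we bounded the concave function $y\log(4/y)$ by its tangent at $1/3$. Altogether,
\[
\frac1{d^2}\int P(F-d\omega_0)\le\frac{1-y}8+0.022y^2+0.0253y+0.9(1.176-0.175y)\Big(\frac1{18}+\frac{y(u+1.16)}{12}\Big).
\]
At $u=1.8$ the right side is at most $0.1838+0.1527y$. Its slope in $u$ is at least $0.083y$.
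\end{proof}

For $d\le4$, the function $B$ is convex in $d$, and its slope in $u$ is at least $0.057$. Evaluating it at $u=1.8$ and $d=0,1,4$ gives
\begin{equation}\label{eq:Bvalues}
B\le0.244\quad(d\le1),\qquad B\le0.24-0.057(1.8-u)\quad(1\le d\le4).
\end{equation}
In particular, for all $d$, the number $s=Bd+u/2-k/4$ satisfies $S\le sd$ and $0\le s\le d/4+(u-1)/2$.

\subsection{The change of temperature}

Write $\phi'=\partial_\beta\phi(b,h)$ and $\theta=\theta_b$. By (P1) at inverse temperature $b$,
\[
\phi(b,h)=\Psi(0,h)-\frac1{2b^2}\int_0^\theta t\zeta_b\de t+\frac{u^2}{4b^2},\qquad\int_0^\theta t\zeta_b\de t=b^3\phi'-\frac{b^4-\theta^2}2 .
\]
Substitute these into \eqref{eq:B} and \eqref{eq:C}, and use $\phi(b,h)\le\phi(\beta,h)-(\beta-b)\phi'$. We obtain
\begin{equation}\label{eq:master}
\beta^2\big[\cC-\phi(\beta,h)\big]\le\frac{d^2}4-\frac{Av}2+\frac K4+\frac{\beta^2}z\log\Big(1+\frac{zsd}{b^2}\Big)-\frac{d^2(2\beta+b)}{2(\beta+b)^2}\,\phi' .
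\end{equation}
We have $\phi'\ge(b^4-\theta^2)/(2b^3)=u(2-u/b^2)/(2b)$, and $b/\beta\ge\sqrt3/2$ by \eqref{eq:b2}. So the last term of \eqref{eq:master}, with its sign, is at most $-0.178\,u(2-u/b^2)\,d^2/b^2$.

For the logarithm, let $\delta=d/\beta^2$. If $\alpha=zs\le1$, then
\[
\log\Big(1+\frac{\alpha\delta}{1-\delta}\Big)=\sum_{j\ge1}\frac{1-(1-\alpha)^j}{j}\,\delta^j\le\alpha\delta+\frac{\delta^2}{1-\delta}\Big(\alpha-\frac{\alpha^2}2\Big).
\]
For $\alpha\ge1$, the left side minus $\alpha\delta$ is decreasing in $\alpha$. Let $\Xi(s)=s-zs^2/2$ for $s\le1/z$, and $\Xi(s)=1/(2z)$ otherwise. Then \eqref{eq:master} yields
\begin{equation}\label{eq:final}
\frac{\beta^2}{d^2}\big[\cC-\phi(\beta,h)\big]\le B+E-\frac14,\qquad E=\frac1{b^2}\Big[\Xi(s)-0.356u+0.178\frac{u^2}{b^2}\Big]_+ .
\end{equation}
The function $\Xi$ is concave, so $\Xi(s)\le0.07875+0.685s$ and $\Xi(s)\le0.315+0.37s$.

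Suppose $d\le1$. By \eqref{eq:b2}, $u^2/b^2\le u/v\le1-d/2.8$. The first tangent gives $E\le(0.108d-0.099)_+/(1+d+d^2)\le0.003$. So $B+E\le0.247$.

Suppose $d\ge1$. By \eqref{eq:b2}, $u^2/b^2\le u/(u+2)\le0.2244+0.1386u$. The second tangent gives
\[
E\le\frac{(0.17+0.0925d-0.146u)_+}{(u+d)^2-d}.
\]
The right side is convex in $u$, as a product of nonnegative, nonincreasing convex functions. At $u=1.8$ it is at most $0.0095$. At $u=1$ it is at most $0.039$, and at most $0.019$ if $d\ge4$. Hence $E\le0.0095+0.037(1.8-u)$, and $E\le0.0095+0.012(1.8-u)$ if $d\ge4$. By \eqref{eq:Bvalues}, $B+E\le0.2495$ for $1\le d\le4$. For $d>4$ the resulting bound on $B+E$ is linear in $1/k\in[0,1/3]$, and is at most $0.245$ at both ends.

In all cases $B+E-1/4\le-1/2000$, and \eqref{eq:final} proves the proposition. \qed

\section{Proof of Proposition \ref{prop:gaussian}}\label{sec:gaussian}

Let $X=h+\sqrt\theta g$ and $\psi(x)=\max_m\{xm+\ent(m)+U_{A,K}(m)\}$. For $x>0$, the maximizer $m=\psi'(x)$ is the unique positive solution of
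\[
x=\xi(m):=\arctanh m+m(A-Ka).
\]
It is unique because $\xi$ is convex on $[0,1)$ and $\xi(0)=0$. Away from the origin,
\[
\psi''=\frac a{1+aD},\qquad D=A+K(2-3a).
\]
If $K>1+A$, then $\psi'$ jumps at the origin, and $\E\psi''(X)$ includes this atom. In expectations below, $m=\psi'(X)$.

\begin{lemma}\label{lem:gauss}
Let $A\ge0$ and $K>0$, and suppose $\theta\,\E a^2\ge\E m^2$. Then $J:=\E\psi''-\E a+A\,\E a^2>0$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:gaussian}]
We have $\cR(\theta)=\inf_{A,K\ge0}C$, where $C=\E\psi(X)+(v^2-2Av+K)/(4\beta^2)$. Testing $\psi$ with a constant $a\in(v/\beta^2,1/\beta)\cap(0,1)$ shows that the minimizers exist and are locally bounded in $\theta$. Hence $\cR$ is locally Lipschitz. For almost every $\theta$, at any minimizer,
\[
2\cR'(\theta)=\E\psi''+(A-v)/\beta^2 .
\]
Optimality in $A$ and $K$ gives $\E a\ge v/\beta^2$ and $\E a^2\le1/\beta^2$, with equality in the latter if $K>0$.

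If $K>0$, then $\theta\,\E a^2=1-v/\beta^2\ge\E m^2$, so $2\cR'\ge J>0$. If $K=0$ and $A>0$, then
\[
2\cR'\ge A\Big(\frac1{\beta^2}-\E\frac{a^2}{1+Aa}\Big)>0 .
\]
If $A=K=0$, then $2\cR'=\E\sech^2X-v/\beta^2\ge0$. This expression is analytic in $\theta$ and not identically zero, so it vanishes only at isolated points. Thus $\cR'>0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gauss}]
Suppose $J\le0$. Write $\eps=\E a^2$ and $p=\gamma_\theta$.

\medskip\noindent{\bf Step 1. Bound the slope of $p$.}
Since $\psi''\ge a(1-aD)$, we have $J\ge K\,\E[a^2(3a-2)]$. Hence $\E a\le\E a^3/\E a^2\le2/3$. Also $\E a\ge A\,\E a^2\ge A(\E a)^2$. So $\theta\eps\ge\E m^2\ge1/3$, and $\theta\eps\ge1/2$ if $A\ge2$. As $p'\le\gauss(1)/\theta$, we get $p'\le\sigma\eps$, where $\sigma=8/11$ in general and $\sigma=1/2$ if $A\ge2$.

\medskip\noindent{\bf Step 2. Reduce to linear densities.}
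For $\ell\in\R$, let $R=a-\ell a^2$, and consider the signed measure $\varrho=R\de x-{\rm d}m(x)$ on $[0,\infty)$, with $m(0-)=0$. Then
\[
J=(A-\ell)\eps-\int p\de\varrho .
\]
On $x>0$, the density of $\varrho$ is $a^2[D/(1+aD)-\ell]$. The bracket increases with $x$, because its derivative in $a$ is $-(3K+D^2)/(1+aD)^2$. So $\varrho$ is negative to the left of some point $x_c$ and positive to its right. Compare $p$ with the line of slope $\sigma\eps$ through $(x_c,p(x_c))$. This gives
\begin{align}
\int p\de\varrho&\le\sigma\eps\int x\de\varrho&&\text{if }\textstyle\int R\de x=1,\label{eq:lin1}\\
\int p\de\varrho&\le\sigma\eps\int xR_+\de x&&\text{if }\textstyle\int R\de x\le1.\label{eq:lin2}
\end{align}
For \eqref{eq:lin2}, put $c=(p(x_c)-\sigma\eps x_c)_+$, and use $p\ge c$ on $[0,x_c]$ and $p\le c+\sigma\eps x$ beyond. (If $x_c=\infty$, there is nothing to prove.) We reach a contradiction once we find $\ell$ for which one of these bounds is less than $(A-\ell)\eps$.

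\medskip\noindent{\bf Step 3. The case $A\ge2$.}
Take $\ell=A/2$. Then $R\le\bar R:=\int_0^a(1-As)_+\de s$. Since $\xi\le A+\frac12\log(4/a)$, integration by parts gives, with $L=A+\frac12\log(4A)+\frac34$,
\[
\int\bar R\de x\le\frac L{2A}<1,\qquad\int x\bar R\de x\le\frac{L^2+5/16}{4A}<A .
\]
So \eqref{eq:lin2} applies with $\sigma=1/2$, and gives the contradiction.

\medskip\noindent{\bf Step 4. The case $A<2$, $K\le1+A$.}
Here $m$ has no jump, and $a\de x=(1+aD)\de m$. The value $\ell=(35A-14K)/(35+28A-16K)$ gives $\int R\de x=1$. Put $N=70+56A-32K>0$, so that
\[
N(A-\ell)=56A^2+28K-32AK .
\]
Differentiating in $m$ verifies that
\[
\varrho((x,\infty))=ma^2\Big(\frac{A-\ell+2K}4-\frac{3K\ell}7a\Big).
\]
Integrating this against ${\rm d}x$, we find
\begin{equation}\label{eq:poly}
N\int x\de\varrho=\frac{21}2K+\frac72A^2+7AK+\frac73A^3-\frac{15}4K^2-A^2K-\frac12AK^2+\frac1{15}K^3 .
\end{equation}
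The last four terms have a negative sum. Therefore
\[
N\Big[\frac{11}8(A-\ell)-\int x\de\varrho\Big]\ge68A^2+K(28-51A).
\]
The right side is linear in $K$ and nonnegative at $K=0$. At $K=1+A$ it equals $17A^2-23A+28>0$. So \eqref{eq:lin1} gives the contradiction.

\medskip\noindent{\bf Step 5. The case $A<2$, $K>1+A$.}
Let $\xi_1$, $\ell$ and $N$ be the quantities of Step 4 at $K_1=1+A$. Then $\ell=(21A-14)/(19+12A)<7/8$, so $R\ge0$. For $j=1,2$,
\[
\int x^{j-1}R\de x=\frac1j\int_0^1\xi_+^j\,(1-2\ell a)\de a .
\]
Both integrals are at most their values at $K_1$. Indeed, $(\xi_1-\xi_+)/(ma)=\min\{\xi_1/(ma),K-K_1\}$ and $\xi_1+\xi_+$ are nonnegative and nonincreasing in $a$. The factor $1-2\ell a$ changes sign at most once, from positive to negative, and $\int_0^1ma(1-2\ell a)\de a=\frac4{15}(1-8\ell/7)>0$.

Hence $\int R\de x\le1$. At $K_1$ we have $\int xR\de x=\int x\de\varrho+\log2+(A-1)/4$. By \eqref{eq:poly},
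\[
N\Big[\frac{11}8(A-\ell)-\int xR\de x\Big]\ge14.84-35.34A+22.05A^2-0.9A^3 .
\]
With $t=A-1\le1$, the right side is at least $0.65+6.06t+18.45t^2>0$. So \eqref{eq:lin2} gives the contradiction.
\end{proof}

\section{Proofs of Theorems \ref{thm:states} and \ref{thm:sync}}

\subsection{Proof of Theorem \ref{thm:states}}

Write $\zeta=\zeta_\beta$, $\theta=\theta_\beta$ and $u=\beta^2-\theta$. Let $(\nu,\phi(\beta,h))$ be a limit point of the given sequence. By \eqref{eq:strict} and \eqref{eq:law}, $t=\theta(\nu)\ge\theta$ and $\nu$ is the law of $\tanh X_t$. In particular, $\E\tanh^2X_t=t/\beta^2$. By \eqref{eq:Ito}, to conclude that $t=\theta$ it suffices to show that
\[
y(t):=\beta^2\E\sech^4X_t<1\qquad\text{for }t>\theta .
\]

If $u\le1$, then $y(t)<\beta^2\E\sech^2X_t\le u\le1$. Suppose $u>1$, and let $P_t=\beta^2p(t,\cdot)$. We claim that $P_\theta'-\tanh(x)P_\theta\le0.27x$. If $\beta$ is marginal, this follows from Proposition~\ref{prop:density}(a). Otherwise $X_\theta=h+\sqrt\theta g$, and we use a comparison familiar from work on the de Almeida-Thouless line. The quantity $\E\sech^2(\theta+\sqrt\theta g)$ is the minimum mean square error of a random sign in Gaussian noise, so it is at most $1/(1+\theta)$. But $\E\sech^2X_\theta=u/(u+\theta)>1/(1+\theta)$. Hence $h\le\theta$, and $P_\theta/\cosh$ is nonincreasing, which proves the claim.

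As in the proof of Lemma~\ref{lem:forward}(b), the claimed inequality persists for $t\ge\theta$, where $\zeta=1$. At any such $t$ with $y(t)=1$, the first inequality in \eqref{eq:parts} then holds with $z=1$. It gives $p_3>2/3$, and so $y'(t)=4-6p_3<0$. Since $y(\theta)\le1$, we conclude that $y<1$ after $\theta$. Thus $\nu=\nu_\star$.

To prove \eqref{eq:TAPeq}, we first show that every limit point $(\nu,e)$, with no constraint, satisfies
\begin{equation}\label{eq:flat}
e\le\phi(\beta,h)+o(|\theta(\nu)-\theta|).
\end{equation}
Only the case $\theta(\nu)=\theta-d<\theta$ needs an argument. Proposition~\ref{prop:guerra} with $\zeta(\cdot+d)$ and $U=0$ gives
\[
e\le\Phi(d,h)-\frac u2-\frac1{2\beta^2}\int_d^\theta(t-d)\zeta(t)\de t+\frac{(u+d)^2}{4\beta^2}.
\]
At $d=0$ the right side is $\phi(\beta,h)$. Its derivative there is at most $\frac12[\beta^{-2}\int_0^{\beta^2}\zeta-\chi(0,h)]$, which vanishes by \eqref{eq:Ito}, (P2) and (P3). This proves \eqref{eq:flat}.

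Let $\widehat\bbm^n$ be the $\tanh$ term in \eqref{eq:TAPeq}, and let $\bbm_s=(1-s)\bbm^n+s\widehat\bbm^n$. Concavity of the entropy and the bound $\|\bW\|_{\rm op}\le3$ give
\[
\cG_{\beta,h}(\bbm_s)\ge\cG_{\beta,h}(\bbm^n)+\frac sn\sum_{i=1}^n\kl(m_i^n\|\widehat m_i^n)-C_\beta s^2 .
\]
Also $|Q(\bbm_s)-Q(\bbm^n)|\le4s$. Apply \eqref{eq:flat}, divide by $s$, and let $s\downarrow0$. The average relative entropy tends to zero, and Pinsker's inequality gives \eqref{eq:TAPeq}. \qed

\subsection{Proof of Theorem \ref{thm:sync}}

By a change of signs, assume $\bx=\ones$. Write $\bar m=\langle\ones,\bbm\rangle/n$. For every $t$,
\[
\cG^{\bY}_\beta(\bbm)\ge\cG_{\beta,\beta\lambda t}(\bbm)-\beta\lambda t^2/2,\qquad\text{with equality at }t=\bar m .
\]
The maximum in Theorem~\ref{thm:main} is $1$-Lipschitz in $h$, so it converges uniformly on compact sets of $h$. This proves \eqref{eq:sync} for the TAP maximum. It also shows that every limit $t$ of $\bar m^n$ lies in $\mathcal T$. Along the corresponding subsequence, $\cG_{\beta,\beta\lambda t}(\bbm^n)\to\phi(\beta,\beta\lambda t)$. The proof of Theorem~\ref{thm:states} applies along subsequences and for all fields at once, so the TAP equations follow.

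The same identity holds for the Hamiltonian on $\{\pm1\}^n$, where the mean spin takes only $n+1$ values. This gives the formula for $\log Z_n(\beta,\lambda)$. It also shows that the Gibbs mass outside any neighborhood of $\mathcal T$ is exponentially small. \qed

\appendix

\section{Proof of Proposition \ref{prop:guerra}}\label{app:guerra}

Let $L_n(q,U)=\max_{Q(\bbm)=q}\{\cG_{\beta,h}(\bbm)+n^{-1}\sum_iU(m_i)\}$ and $\theta=\beta^2q$. We first show that $\E L_n(q,U)\le\cB(\theta,\zeta,z,U)$. The case $\theta=0$ is immediate. By continuity, we may restrict the maximum to a finite set, and assume that $\zeta=\zeta_j$ on $[t_j,t_{j+1})$, where $0=t_0<\dots<t_k=\theta$ and $0<\zeta_0<\dots<\zeta_{k-1}<z$.

Let $(w_\alpha)$ be the Ruelle probability cascade with these parameters. Let $Z_1,\dots,Z_n$ and $Y$ be independent centered Gaussian fields on its leaves, with covariances $t_{\alpha\wedge\alpha'}$ and $t_{\alpha\wedge\alpha'}^2/(2\beta^2)$ respectively. Compare the processes
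\[
\frac\beta2\langle\bbm,\bW\bbm\rangle+\sqrt n\,Y(\alpha)\qquad\text{and}\qquad\sum_im_iZ_i(\alpha).
\]
The first covariance minus the second is $n(\beta^2\langle\bbm,\bbm'\rangle/n-t_{\alpha\wedge\alpha'})^2/(2\beta^2)$. This is nonnegative and vanishes on the diagonal. For $c\ge1$, the function $\log\sum_\alpha w_\alpha(\sum_\bbm e^{cu_{\bbm,\alpha}})^{1/c}$ has nonpositive mixed second derivatives. Apply Gaussian interpolation, let $c\to\infty$, and use the recursive formula for cascades \cite[Theorem 2.9]{Pan13}. This gives
\[
\E L_n(q,U)\le\Psi^U(0,h)-\frac1{2\beta^2}\int_0^\theta t\zeta\de t+\frac{v^2}{4\beta^2},
\]
where $\Psi^U$ solves \eqref{eq:PDE} on $[0,\theta]$ with terminal value $\log2\cosh+f_U$.

Let $\Delta_j=(\Psi^U-\Psi)(t_j,X_{t_j})$. On $[t_j,t_{j+1}]$, the transition kernel of $X$ is the heat kernel tilted by $e^{\zeta_j\Psi}$. So the Cole-Hopf formula reads $e^{\zeta_j\Delta_j}=\E[e^{\zeta_j\Delta_{j+1}}\mid X_{t_j}]$. Since $\zeta_j\le z$, Jensen's inequality gives $e^{z\Delta_0}\le\E e^{zf_U(X_\theta)}$. This proves the bound on $\E L_n$.

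By Gaussian concentration, $L_n-\E L_n\to0$ almost surely for a countable dense set of triples $(q,U,h)$. Given $\bbm$ and $q'$, move $\bbm$ toward $\bm0$ or toward $\sign(\bbm)$. This produces $\bbm'$ with $Q(\bbm')=q'$ and $\|\bbm-\bbm'\|_2^2/n\le|Q(\bbm)-q'|$. Hence $L_n$ and $\E L_n$ are equicontinuous, and the convergence holds for all triples at once. The first claim follows. The second follows from (P4) and the same equicontinuity. \qed

\section{Proofs of Lemmas \ref{lem:backward} and \ref{lem:forward}}\label{app:shape}

\begin{proof}[Proof of Lemma \ref{lem:backward}]
Let $\cL=\partial_t+\frac12\partial_x^2+\zeta M\partial_x$ and $a=1-M^2$. Differentiating \eqref{eq:PDE} gives
\[
\cL M=0,\qquad\cL a=-\chi^2,\qquad\cL\chi=-\zeta\chi^2,\qquad\cL\chi_x=-3\zeta\chi\chi_x .
\]
At the terminal time, $\chi=a$ and $\chi_x=-2Ma$. For the diffusion started at $(t,x)$, we therefore have $a=\E a_{b^2}+\int_t^{b^2}\E\chi^2$ and $\chi=\E a_{b^2}+\int_t^{b^2}\zeta\,\E\chi^2$. This gives $\zeta(t)\le r\le1$. The Feynman-Kac formula for $\chi_x$ gives $|\chi_x|\le2e^{3b^2}a$. The same formula, stopped at $x=0$, gives $\chi_x\le0$ on $x\ge0$.

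Let $N=a\chi_x+2M\chi^2=a^2r_x$. The displayed identities give
\[
\cL N+2MrN_x-\Big[\frac{2M\chi_x}a+3\chi(r-\zeta)\Big]N=-2M\chi^3(r-\zeta)\le0\qquad\text{on }x\ge0 .
\]
The function $N$ and all coefficients are bounded, and $N$ vanishes at $x=0$ and at the terminal time. The maximum principle gives $N\ge0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:forward}]
Each claim says that an explicit function of $p$ is monotone, and is preserved under weak limits. For (a) and (b) we may thus assume that $\zeta$ is a step function, keeping the value $\zeta(t-)$ and keeping $\zeta=0$ before $\tau$. Extend $p$ evenly to $\R$, and let $\tilde p=pe^{-\zeta\Phi}$. Where $\zeta$ is constant, $\tilde p$ solves the heat equation. At a jump of size $\delta$, it is multiplied by $e^{-\delta\Phi}$, which decreases in $|x|$.

For (a), the ratio $\tilde p/\gamma_t$ is initially constant. Jumps keep it nonincreasing. So does the heat flow, because the kernel of reflected Brownian motion is totally positive of order two.

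For (b), let $N=p_x-\zeta Mp=e^{\zeta\Phi}\tilde p_x$. Where $\zeta$ is constant, $\cL^*N=0$ and $N(t,0)=0$, while $\cL^*(Cx)=C\zeta(M+x\chi)\ge0$. At a jump, $N$ decreases on $x\ge0$. So the bound $N\le Cx$ propagates by the maximum principle.

For (c), use the Euler scheme for \eqref{eq:SDE} with step $\delta$. After the first step, $pe^{x^2/2\delta}$ is a multiple of a hyperbolic cosine. Each later step applies the map $T(x)=x+\delta\zeta M(t,x)$ and then convolves with a Gaussian. Under $T$, the ratio $pe^{x^2/2t}$ is transported and multiplied by $e^{(T(x)^2-x^2)/2t}/T'(x)$. This factor increases in $|x|$ by Lemma~\ref{lem:backward}. Under the convolution, the new ratio at $x$ is the average of the old one against a Gaussian with mean $tx/(t+\delta)$ and fixed variance. Both operations preserve monotonicity in $|x|$.
\end{proof}

\end{document}
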